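\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=26truemm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{fact}[definition]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newtheorem{notation}[definition]{Notation}

\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\fst}{f^{\mathrm{st}}}
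\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Branching Formula and Quantization Conditions]
{Branching Formula for Affine Toda Functions and the Nekrasov--Shatashvili Quantization Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Nekrasov--Shatashvili quantization conditions for the periodic Toda lattice and the elliptic Calogero--Moser system of every affine root system, when the instanton parameter is below a bound independent of the state. Their solutions give an explicit orthogonal basis of eigenfunctions, whose squared norms are Hessians of the Yang--Yang function. For all other values of the parameter, the spectrum is obtained by analytic continuation. The proof rests on a convergent branching formula from affine type to finite type for the asymptotically free eigenfunctions.
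\end{abstract}

\maketitle

\section{Introduction}

Fix an affine root system, twisted or untwisted, with finite Weyl group $W$ acting on a Euclidean space $V$. Let $H$ be its periodic Toda operator or its elliptic Calogero--Moser operator, acting on $L^2(X)$ (Definition \ref{def:H}). It depends on a real parameter $\tau$, and $\Lambda=e^{-h\tau}$ is the instanton parameter. The non-stationary equation of $H$ has an asymptotically free solution $f(u|\sigma,\kappa)$, a power series with recursively given rational coefficients (Definition \ref{def:f}). As $\kappa\to0$, it behaves like $e^{\cW/\kappa}\fst$. Adding elementary terms to $\cW$ gives the Yang--Yang function $Y$ (Definition \ref{def:Y}).

The function $e^{(\sigma,x)}\fst(u|\sigma)$ solves the eigenvalue equation of $H$ for a continuum of values of $\sigma$, but it does not satisfy the boundary conditions. We determine which linear combinations do, and thereby diagonalize $H$. In the statement, $P^{++}$ is the set of regular dominant weights, $\sA$ is the alcove, $y_0$ is one of its vertices, and $e^G$ is an explicit product of powers of gamma functions.

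\begin{theorem*}{\bf \ref{thm:main}.}
There is $\tau_0$ such that the following hold for $\tau>\tau_0$. For each $n\in P^{++}$, the equation
\begin{equation}\label{eq:intro}
\nabla Y(\lambda)=2\pi n
\end{equation}
has a unique solution $\lambda_n\in V$. The functions
\[
\Psi_n(x)=\sum_{w\in W}\det(w)\,
e^{\ii(w\lambda_n,x)-2\pi\ii(wn,y_0)+G(\ii w\lambda_n)}\,\fst(u|\ii w\lambda_n)
\]
form an orthogonal basis of $L^2(X)$, and
\[
H\Psi_n=E_n\Psi_n,\qquad E_n=2(\partial_\tau Y)(\lambda_n),\qquad
\|\Psi_n\|^2=|W|\vol(\sA)\det Y''(\lambda_n).
\]
The $E_n$ continue analytically to all values of $\tau$ for which $H$ is defined, and give the whole spectrum with multiplicities.
\end{theorem*}

For example, for the Toda lattice of an untwisted type, (\ref{eq:intro}) says that
\[
\lambda\log\Lambda^{-1}+2\sum_{\alpha>0}\alpha\,\arg\Gamma\bigl(1+\ii(\lambda,\alpha^\vee)\bigr)-h\,\nabla_\lambda\cW(\ii\lambda)
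\]
is $2\pi$ times a regular dominant weight of the finite root system. Without the last term, this is the asymptotic Bethe ansatz of Sutherland \cite{Su}.

Nekrasov and Shatashvili \cite{NS} predicted from gauge theory that equations of the form (\ref{eq:intro}) describe the spectra of these systems exactly. For the Toda lattice of type A, the spectral problem was solved by separation of variables \cite{Gu,Sk,PG,KL,An}, and the answer was matched with their prediction in \cite{KT,MY}. For other root systems, integrability and general properties of the joint eigenfunctions were studied in \cite{GW,Et,Ch}. The elliptic system has been treated by the Bethe ansatz for integral couplings \cite{FV}, and by perturbation theory around the trigonometric limit \cite{KoTa,La}, which is the opposite regime $\tau\to0$. Numerical tests of its quantization conditions are given in \cite{HSZ}. To our knowledge, the theorem is new for the Toda lattice outside type A, and for the elliptic system with general coupling already in type $A_r$, $r\ge2$. The series $f$ is the instanton partition function with a full surface defect, up to normalization. See \cite{Br,BE} for the Toda case, and \cite{Ne} for the elliptic case of type A. We take its limit $\cW$ as the definition of the Nekrasov--Shatashvili superpotential, and we use no gauge theory.

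Our starting point is the paper of Hoshino, Ohkubo and Shiraishi \cite{HOS}. They expanded the $q$-Toda function of type $B_N$ in those of type $A_{N-1}$ by means of a contiguity relation, and they asked about other types and about convergence. We answer both questions for the differential Toda equation (Theorem \ref{thm:branching}). In affine type, the regions of convergence attached to the different Levi subsystems cover $V$. This reduces the boundary conditions of the periodic lattice to those of open lattices.

Several further ideas come from earlier work. Dividing by the constant term to take the stationary limit follows Shiraishi \cite{Sh}. A shift of order $\kappa$ also produces $\nabla\cW$ in the rank one connection formulas of \cite{BIPT}. Checking regularity only in codimension one goes back to Heckman and Opdam \cite{HO}. Hessian norm formulas were related to stationary phase by Reshetikhin and Varchenko \cite{RV}. Completeness was proved by deformation of the coupling in \cite{Do,Em} for delta potentials.

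We do not prove (\ref{eq:intro}) itself for $\tau\le\tau_0$, where the series $\cW$ need not converge. Nor do we treat the $q$-Toda lattice, for which quantization conditions were conjectured in \cite{HM}. The non-stationary equation proved in \cite{DK} would be a natural starting point for that case.

Section \ref{sec:def} contains the definitions and the statements. The branching formula is proved in Section \ref{sec:branching}, and the main theorem in Section \ref{sec:main}.

\section{Affine Toda and Calogero--Moser functions}\label{sec:def}

\begin{notation}
Let $I=\{0,\dots,r\}$ index an indecomposable Cartan matrix of affine type. Choose vectors $\alpha_j$ ($j\in I$) spanning a Euclidean space $V$ of dimension $r$, such that this matrix is $((\alpha_j^\vee,\alpha_k))$. Here $\alpha^2=(\alpha,\alpha)$ and $\alpha^\vee=2\alpha/\alpha^2$. The form is extended bilinearly to $V_\C$. The simple affine roots and the alcove are
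\[
a_j(y)=(\alpha_j,y)-1,\qquad \sA=\{y\in V\mid a_j(y)<0\ \ (j\in I)\}.
\]
For $\beta=\sum\beta_ja_j$, put $\bar\beta=\sum\beta_j\alpha_j$ and $\hgt\beta=\sum\beta_j$. Let $\delta$ be the combination with coprime positive integer coefficients such that $\bar\delta=0$, and put $h=\hgt\delta$.

The reflections $s_j(y)=y-a_j(y)\alpha_j^\vee$ generate the affine Weyl group $\widehat W$. We write $\bar w$ for the linear part of $w\in\widehat W$, $W$ for the group of linear parts, and $M$ for the lattice of translations in $\widehat W$. A vector is called regular if its stabilizer in $W$ is trivial. The set of affine roots is $R=\widehat W\{a_j\}_{j\in I}$, and $R_+$ consists of those of positive height. The $M$-orbit of $a\in R$ is $a+p_a\Z$ for some integer $p_a\ge2$. The finite set
\[
\Sigma=\{a\in R\mid 0<\hgt a<p_a\}
\]
contains one root from each orbit.

Fix a vertex $y_0$ of $\sA$ whose stabilizer maps onto $W$. Let $P^{++}$ be the intersection of the lattice dual to $M$ with an open Weyl chamber. The functions
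\begin{equation}
\chi_n(y)=\sum_{w\in W}\det(w)\,e^{2\pi\ii(wn,\,y-y_0)}\qquad(n\in P^{++})
\end{equation}
are anti-invariant under $\widehat W$. They form an orthogonal basis of $L^2(\sA)$, with $\|\chi_n\|^2=|W|\vol(\sA)$.
\end{notation}

For $x\in V$, set $u_j=e^{(\alpha_j,x)-\tau}$, $u^\beta=\prod_ju_j^{\beta_j}$ and $\Lambda=u^\delta=e^{-h\tau}$. The derivative $\partial_\tau$ is taken at fixed $x$.

\begin{definition}\label{def:H}
Let $H=-\Delta+U$ on $L^2(X)$, where $U$ and $X$ are given by one of the following.
\begin{align*}
\mathrm{(T)}\qquad&U=\sum_{j\in I}\alpha_j^2\,u_j,&&X=V,&&\tau\in\R,\\
\mathrm{(C)}\qquad&U=\sum_{a\in R_+}\bar a^2\,g_a(g_a-1)\frac{u^a}{(1-u^a)^2},&&X=\tau\sA,&&\tau>0.
\end{align*}
The couplings $g_a\ge1$ are constant on $\widehat W$-orbits. We take the Friedrichs extension from $C_c^\infty(X)$.
\end{definition}

Case (T) is the periodic Toda lattice. Arbitrary positive coefficients of the exponentials can be brought to this form by translating $x$. In case (C), the terms from the $M$-orbits of $\pm a$ add up to a Weierstrass function with periods $p_a\tau$ and $2\pi\ii$, plus a constant. So (C) is the elliptic Calogero--Moser system, including its twisted versions. Its form domain is $H_0^1(X)$ by Hardy's inequality.

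\begin{definition}\label{def:f}
The asymptotically free solution $f(u|\sigma,\kappa)\in\R(\sigma,\kappa)[[u_0,\dots,u_r]]$ is the unique series with $f(0|\sigma,\kappa)=1$ and
\[
(H+2\kappa\partial_\tau+\sigma^2)\,e^{(\sigma,x)}f=0 .
\]
Equivalently,
\begin{equation}\label{eq:rec}
\cD f=Uf,\qquad \cD u^\beta=d_\beta u^\beta,\qquad
d_\beta=d_\beta(\sigma)=\bar\beta^2+2(\sigma,\bar\beta)+2\kappa\hgt\beta .
\end{equation}
The superpotential and the stationary limit are the coefficientwise limits
\[
\cW(\sigma)=\lim_{\kappa\to0}\kappa\log f,\qquad
\fst(u|\sigma)=\lim_{\kappa\to0}e^{-\cW/\kappa}f .
\]
\end{definition}

By Proposition \ref{prop:limit} below, these limits exist and $\cW$ is a series in $\Lambda$ alone. That proposition also provides a strip $\sS=\{\sigma\in V_\C\mid|\re\sigma|<c\}$ and a number $\eta>0$ such that, for $\sigma\in\sS$ and $e^{-\tau}<\eta$, the series $\cW$ converges and $\fst$ defines an analytic function on $X$.

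Next we recall the finite types. Let $J$ be a proper subset of $I$. The $s_j$ ($j\in J$) generate a finite group $\widehat W_J$, isomorphic to its linear part $W_J$. Let $R_J^+$ be the set of positive roots of the finite root system with basis $(\alpha_j)_{j\in J}$. Fix a point $y_J$ with $a_j(y_J)=0$ for $j\in J$, and put
\[
z=x-\tau y_J,\qquad \mu=\sigma+\kappa y_J .
\]
Then $u_j=e^{(\alpha_j,z)}$ for $j\in J$. If we set $u_k=0$ for $k\notin J$, then $f$ becomes a series $f^J(u|\mu)$ which depends on $(\sigma,\kappa)$ only through $\mu$. In case (T), it is the asymptotically free eigenfunction of the open Toda lattice, and it is entire in $u$ for $\mu\in\sS$.

\begin{fact}\label{fact:open}
In case {\rm(T)}, the following hold.

{\rm(1) (\cite{Ko,GW})} For each homogeneous $W_J$-invariant polynomial $P$, there is a differential operator
\[
H_P=P(\partial)+\sum_{\beta\neq0}u^\beta P_\beta(\partial),\qquad \deg P_\beta+2\hgt\beta\le\deg P,
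\]
polynomial in $(u_j)_{j\in J}$, such that $H_P\,e^{(\mu,z)}f^J=P(\mu)\,e^{(\mu,z)}f^J$.

{\rm(2) (\cite{Ha}, \cite[Chapter 15]{Wa}; see \cite{Chh} for this normalization)} The class one Whittaker function
\[
K^J_\mu(z)=\sum_{w\in W_J}c_J(w\mu)\,e^{(w\mu,z)}f^J(u|w\mu),\qquad
c_J(\mu)=\prod_{\alpha\in R_J^+}\Gamma\bigl(-(\mu,\alpha^\vee)\bigr),
\]
is holomorphic in $\mu$. It has moderate growth in $z\in V$, locally uniformly in $\mu$.
\end{fact}

Here, moderate growth means that the function and each of its derivatives are $O(e^{C|z|})$, with $C$ depending on the derivative.

Let $P_1,\dots,P_N$, where $N=|W_J|$, be a homogeneous basis of $\C[V]$ over $\C[V]^{W_J}$. The following is our branching formula. Derivatives take the place of the shifts of the spectral parameter that appear in \cite{HOS}.

\begin{theorem}\label{thm:branching}
In case {\rm(T)}, there are unique series $e_l\in\C(\sigma,\kappa)[[u]]$, invariant under $\mu\mapsto w\mu$ for $w\in W_J$, such that
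\begin{equation}\label{eq:branching}
f(u|\sigma,\kappa)=\sum_{l=1}^Ne_l(u|\sigma,\kappa)\,P_l(\partial+\mu)f^J(u|\mu).
\end{equation}
There is a constant $C$ such that every monomial $u^\beta$ of $e_l$ satisfies
\begin{equation}\label{eq:support}
(\bar\beta,\alpha_j^\vee)\le C\qquad(j\in J).
\end{equation}
The product $e^{-\cW/\kappa}e_l$ expands as a power series in $\kappa$. For regular $\sigma\in\sS$ and $e^{-\tau}<\eta$, each coefficient of this expansion converges and has moderate growth on
\[
\Omega_J=\{x\in V\mid u_k<\eta\ \ (k\in I)\}+\sum_{j\in J}\R_{\ge0}\,\alpha_j^\vee ,
\]
locally uniformly in $(\sigma,\tau)$. The convex open sets $\Omega_J$ contain $0$ and cover $V$.
\end{theorem}

Setting further variables $u_k$ equal to zero gives the corresponding formula for every finite root system and every Levi subsystem.

\begin{definition}\label{def:Y}
For $a\in R$, define an odd holomorphic function on $|\re\nu|<1$ by
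\[
\varphi_a(\nu)=\log\frac{\Gamma(1+\nu)}{\Gamma(1-\nu)}\quad\text{in case {\rm(T)}},\qquad
\varphi_a(\nu)=\log\frac{\Gamma(1+\nu)\Gamma(g_a-\nu)}{\Gamma(1-\nu)\Gamma(g_a+\nu)}\quad\text{in case {\rm(C)}}.
\]
Set
\begin{align*}
\cY(\sigma)&=\frac{\tau\sigma^2}{2}+\sum_{a\in\Sigma}\frac{\bar a^2}{4p_a}\int_0^{(\sigma,\bar a^\vee)}\varphi_a(\nu)\,d\nu+\cW(\sigma),\\
G(\sigma)&=\frac12\sum_{a\in\Sigma}\Bigl(\frac{\hgt a}{p_a}-\frac12\Bigr)\varphi_a\bigl((\sigma,\bar a^\vee)\bigr).
\end{align*}
The Yang--Yang function is $Y(\lambda)=-\cY(\ii\lambda)$ for $\lambda\in V$. Its Hessian is denoted by $Y''$.
\end{definition}

\begin{theorem}\label{thm:main}
In both cases there is $\tau_0$, depending only on the $\alpha_j$ and the $g_a$, such that the following hold.

{\rm(1)} For $\tau>\tau_0$ and $n\in P^{++}$, the equation $\nabla Y(\lambda)=2\pi n$ has a unique solution $\lambda_n\in V$.

{\rm(2)} For $\tau>\tau_0$, the functions
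\begin{equation}\label{eq:Psi}
\Psi_n(x)=\sum_{w\in W}\det(w)\,
e^{\ii(w\lambda_n,x)-2\pi\ii(wn,y_0)+G(\ii w\lambda_n)}\,\fst(u|\ii w\lambda_n)\qquad(n\in P^{++})
\end{equation}
belong to the domain of $H$ and form an orthogonal basis of $L^2(X)$. They satisfy
\[
H\Psi_n=E_n\Psi_n,\qquad E_n=2(\partial_\tau Y)(\lambda_n),\qquad
\|\Psi_n\|^2=|W|\vol(\sA)\det Y''(\lambda_n).
\]

{\rm(3)} Each $E_n$ extends to a real analytic function of $\tau\in\R$ in case {\rm(T)}, and of $\tau>0$ in case {\rm(C)}. For every such $\tau$, these functions list the eigenvalues of $H$ with multiplicities.
\end{theorem}

\begin{remark}
For $H=-\partial_x^2+2e^{-\tau}\cosh x$, we have $\alpha_1=-\alpha_0=1$, $M=4\Z$ and $\Lambda=e^{-2\tau}$. The theorem reads
\[
\tau\lambda+\arg\Gamma(1+2\ii\lambda)+\frac{4\lambda\Lambda}{(1+4\lambda^2)^2}+O(\Lambda^2)\in\frac\pi2\Z_{>0},
\qquad E=\lambda^2+\frac{2\Lambda}{1+4\lambda^2}+O(\Lambda^2).
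\]
\end{remark}

\begin{remark}
The $\Psi_n$ also diagonalize the higher Hamiltonians. The translations $x\mapsto x+2\pi\ii\xi$ with all $(\alpha_j,\xi)\in\Z$ act on the summands of (\ref{eq:Psi}) by characters, and these are distinct for distinct pairs $(w,n)$. Hence $\Psi_n$ is an eigenfunction of every holomorphic differential operator that commutes with these translations and preserves the eigenspaces of $H$ in $L^2(X)$.
\end{remark}

\section{Proof of Theorem \ref{thm:branching}}\label{sec:branching}

The two propositions of this section hold in both cases (T) and (C). We begin with the behavior of $f$ at $\kappa=0$.

\begin{proposition}\label{prop:limit}
There are $c,\eta>0$ with the following properties. The expansion of $f$ at $\kappa=0$ has the form
\[
f=e^{\cW/\kappa}\sum_{m\ge0}\kappa^mf^{(m)}(u|\sigma),\qquad \cW\in\Lambda\,\R(\sigma)[[\Lambda]],\qquad \cW(-\sigma)=\cW(\sigma).
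\]
The series $\cW$ and each $f^{(m)}$ are bounded holomorphic functions on $\sS\times\{|u_j|<2\eta\ (j\in I)\}$. For $e^{-\tau}<\eta$, the Laurent series of $f^{(m)}$ in the exponentials of $x$ converges on $X+\ii V$, and its sum is analytic in $(x,\sigma,\tau)$.
\end{proposition}

\begin{proof}
Let $[\,\cdot\,]$ denote the part of a series supported on the powers of $\Lambda$. Put $\psi=f/[f]$ and $\varepsilon=-2\kappa\partial_\tau\log[f]=\sum_{n\ge1}\varepsilon_n\Lambda^n$. Then (\ref{eq:rec}) gives
\begin{equation}\label{eq:psi}
\cD\psi=(U-\varepsilon)\psi,\qquad \varepsilon=[U\psi],\qquad [\psi]=1 .
\end{equation}
These equations determine the coefficients $\psi_\beta$ by induction on the height, and only the $d_\beta$ with $\bar\beta\ne0$ are inverted. The vectors $\bar\beta$ lie in a lattice. So for small $c>0$ we have
\[
\re d_\beta\ge c\qquad\text{if}\quad\bar\beta\neq0,\quad\sigma\in\sS,\quad|\kappa|\hgt\beta\le c .
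\]
We also take $c$ so small that $|\re(\sigma,\bar a^\vee)|<1$ on $\sS$ for all $a\in R$.

The series $U$ has non-negative coefficients. Let $\xi(t)=\sum_{k\ge1}\xi_kt^k$ be the solution of
\[
c\,\xi=U(t,\dots,t)\,(1+\xi)^2 ,
\]
which converges near $t=0$. By induction, $\sum_{\hgt\beta=k}|\psi_\beta|\le\xi_k$ for $\sigma\in\sS$ and $|\kappa|\le c/k$. By Cauchy's inequality, the coefficient of $\kappa^mu^\beta$ in $\psi-1$ or in $\varepsilon$ is at most $C^{\hgt\beta}(\hgt\beta/c)^m$ in absolute value. Since
\[
f=\psi\,\exp\Bigl(\frac1\kappa\sum_{n\ge1}\frac{\varepsilon_n\Lambda^n}{2nh}\Bigr),
\]
we obtain the expansion and its convergence on a polydisc independent of $m$. We may assume $2\eta<1$. We also obtain $\varepsilon|_{\kappa=0}=-2\partial_\tau\cW$.

Now put $\kappa=0$, and let a star denote the substitution $\sigma\mapsto-\sigma$. If $\bar\beta+\bar\gamma=0$, then $d_\beta=d_\gamma^*$. Therefore
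\[
0=[\psi^*\cD\psi-\psi\,\cD^*\psi^*]=(\varepsilon^*-\varepsilon)[\psi\psi^*],
\]
and $\cW$ is even.

For the last assertion we allow complex $\tau$, with $X$ defined by $\re\tau$, and use induction on $m$. Write $f^{(m)}=\sum_\gamma c_\gamma e^{(\gamma,x)}$. Convergence at $x=0$ gives $\sum|c_\gamma|<\infty$. With $f^{(-1)}=0$, we have
\[
\bigl(\gamma^2+2(\sigma,\gamma)-2\partial_\tau\cW\bigr)c_\gamma=\bigl(Uf^{(m)}+2\partial_\tau f^{(m-1)}\bigr)_\gamma .
\]
Fix $x_0\in X$. For $1\le T\le\infty$, let $\|\cdot\|_T$ be the $\ell^1$-norm with weight $\min\{T,\max\{1,e^{(\gamma,x_0)}\}\}$. Then $\|U\|_\infty$ is finite, and $\|Uf^{(m)}\|_T\le\|U\|_\infty\|f^{(m)}\|_T$. The factor on the left of the last display tends to infinity with $\gamma$. Separating finitely many terms, we get
\[
\|f^{(m)}\|_T\le C+\tfrac12\|f^{(m)}\|_T+\|\partial_\tau f^{(m-1)}\|_\infty\qquad(T<\infty),
\]
with $C$ independent of $T$. Hence $\|f^{(m)}\|_\infty$ is finite, locally uniformly in $(x_0,\sigma,\tau)$.
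\end{proof}

Next we give the branching formula in rank one. Fix $j\in I$. Put $v(u)=u$ in case (T), and $v(u)=g(g-1)u/(1-u)^2$ with $g=g_{a_j}$ in case (C). Define
\[
k(\beta)=(\bar\beta,\alpha_j^\vee),\qquad \theta u^\beta=\tfrac12k(\beta)\,u^\beta .
\]
Thus $\theta$ is the derivative in $x$ along $\alpha_j^\vee/2$, and it acts as $u_j\,d/du_j$ on functions of $u_j$. Let $b_\nu=u_j^{\nu/2}(1+O(u_j))$ be the solution of
\begin{equation}\label{eq:ode}
\theta^2b_\nu=\bigl(\nu^2/4+v(u_j)\bigr)b_\nu .
\end{equation}
Its Wronskian is $b_\nu\theta b_{-\nu}-b_{-\nu}\theta b_\nu=-\nu$. Let $\cM_j$ be the space of pairs $(A,B)$ of power series in $u$ satisfying the following condition.
\begin{itemize}
\item[(T)] $A_\beta=0$ if $k(\beta)>0$, and $B_\beta=0$ if $k(\beta)\ge0$.
\item[(C)] $A$ is even and $B$ is odd under $\beta\mapsto s_j\beta=\beta-k(\beta)a_j$.
\end{itemize}
We let $\widehat W$ act on the spectral parameter by
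\[
w\cdot\sigma=-\kappa\,w(-\sigma/\kappa),\qquad\text{so that}\quad s_j\cdot\sigma=\bar s_j\sigma-\kappa\alpha_j^\vee .
\]
An element $w\in\widehat W_J$ then sends $\mu=\sigma+\kappa y_J$ to $\bar w\mu$.

\begin{proposition}\label{prop:rankone}
Let $\nu=(\sigma,\alpha_j^\vee)+2\kappa/\alpha_j^2$ and $\sigma'=s_j\cdot\sigma=\sigma-\nu\alpha_j$. There is a pair $(A,B)\in\cM_j$, with coefficients in $\C(\sigma,\kappa)$, such that
\begin{equation}\label{eq:rankone}
f(u|\sigma,\kappa)=u_j^{-\nu/2}(A\,b_\nu+B\,\theta b_\nu),\qquad
f(u|\sigma',\kappa)=u_j^{\nu/2}(A\,b_{-\nu}+B\,\theta b_{-\nu}).
\end{equation}
Moreover, $\cW$ is $W$-invariant.
\end{proposition}

\begin{proof}
Define $\bar\cD u^\beta=\bar d_\beta u^\beta$, where $\bar d_\beta=\frac12(d_\beta(\sigma)+d_\beta(\sigma'))$. Directly from (\ref{eq:rec}),
\begin{gather*}
d_{s_j\beta}(\sigma)=d_\beta(\sigma')=d_\beta(\sigma)-\alpha_j^2\nu k(\beta),\\
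d_{\beta+(t-\nu/2)a_j}(\sigma)=\bar d_\beta+\alpha_j^2\bigl(k(\beta)t+t^2-\nu^2/4\bigr)\qquad(t\in\C).
\end{gather*}
By the second identity and (\ref{eq:ode}), the operator $\cD-\alpha_j^2v$ acts on $u_j^{-\nu/2}(Ab_\nu+B\theta b_\nu)$ by replacing $(A,B)$ with
\[
\cL(A,B)=\Bigl(\bar\cD A+\alpha_j^2\bigl(\tfrac12\nu^2\,\theta B+2v\,\theta B+B\,\theta v\bigr),\ \ \bar\cD B+2\alpha_j^2\,\theta A\Bigr).
\]
Put $U'=U-\alpha_j^2v(u_j)$. The first formula in (\ref{eq:rankone}) follows once we solve
\begin{equation}\label{eq:system}
\cL(A,B)=U'\cdot(A,B),\qquad (A,B)|_{u=0}=(1,0)
\end{equation}
in $\cM_j$. The second then follows as well, because $\sigma\mapsto\sigma'$ changes $\nu$ to $-\nu$ and leaves (\ref{eq:system}) unchanged.

We check that $\cM_j$ is stable under $U'$ and $\cL$. In case (T), we have $k(a_l)\le0$ for $l\ne j$, and
\[
2v\,\theta u^\beta+u^\beta\theta v=(k(\beta)+1)\,u^{\beta+a_j}.
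\]
This vanishes for $k(\beta)=-1$, and $k(\beta+a_j)\le0$ for $k(\beta)\le-2$. In case (C), both $U'$ and $\bar d_\beta$ are $s_j$-invariant. Writing $u_j=e^{2t}$, for $B=\sinh kt$ we have
\[
2v\,\theta B+B\,\theta v=\frac{g(g-1)}{4\sinh t}\,\frac{d}{dt}\frac{\sinh kt}{\sinh t}.
\]
This is a linear combination of $\cosh(k-2)t,\cosh(k-4)t,\dots$. In both cases the remaining terms of $\cL$ clearly preserve $\cM_j$.

Grade $\cM_j$ by the total degree in the variables $u_l$ with $l\ne j$. Each graded piece is finite dimensional. The piece of degree zero is spanned by $(1,0)$, which is killed by $\cL$. The operator $\cL$ preserves the degree, and $U'$ raises it. Further, $\cL$ is block triangular with respect to the height, and its $2\times2$ diagonal block at $u^\beta$ has determinant
\begin{equation}\label{eq:det}
\bar d_\beta^{\,2}-\bigl(\alpha_j^2\nu k(\beta)/2\bigr)^2=d_\beta(\sigma)\,d_\beta(\sigma').
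\end{equation}
So $\cL$ is injective, and hence bijective, on each piece of positive degree. This solves (\ref{eq:system}).

For the last assertion, note that $[B]=0$. The pair $(\tilde A,\tilde B)=(A,B)/[A]$ therefore contains no term $\Lambda^n$ with $n\ge1$. It satisfies
\[
\cL(\tilde A,\tilde B)=(U'-\tilde\varepsilon)(\tilde A,\tilde B),\qquad\tilde\varepsilon=-2\kappa\partial_\tau\log[A].
\]
At $u^\beta$ with $\bar\beta\neq0$, this equation determines $(\tilde A_\beta,\tilde B_\beta)$ after division by (\ref{eq:det}). At $\Lambda^n$, its first component determines $\tilde\varepsilon_n$ without any division. By induction, $\tilde A$ and $\tilde B$ are regular at $\kappa=0$. By (\ref{eq:rankone}), so is $\log f(u|\sigma,\kappa)-\log f(u|\sigma',\kappa)$. This gives $\cW(\sigma)=\cW(\bar s_j\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branching}]
Consider the row vector and the $N\times N$ matrix
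\[
\mathbf f=\bigl(f(u|w\cdot\sigma,\kappa)\bigr)_{w},\qquad
\mathsf F=\bigl(P_l(\partial+\bar w\mu)f^J(u|\bar w\mu)\bigr)_{l,w}\qquad(w\in\widehat W_J).
\]
We claim that $\det\mathsf F$ is independent of $u$. Let $P$ be any polynomial. By Fact \ref{fact:open}(1) and induction on $\deg P$, the operator $P(\partial)$ acts on all the functions $e^{(\bar w\mu,z)}f^J(u|\bar w\mu)$ as one and the same operator $\sum_l\omega_l(u)P_l(\partial)$, where the $\omega_l$ are polynomials with $2\deg\omega_l+\deg P_l\le\deg P$. Apply this to $P=\xi P_l$ with $\xi$ linear. The diagonal coefficient $\omega_l$ is then a constant. So the Wronskian of these $N$ functions has constant logarithmic derivatives. On the other hand, $\det\mathsf F$ is a power series in $u$ with constant term $\det(P_l(\bar w\mu))$, which is non-zero for regular $\mu$. This proves the claim.

Formula (\ref{eq:branching}) and the invariance force $(e_l)=\mathbf f\,\mathsf F^{-1}$, and this vector has both properties. Since $\cW$ is $W$-invariant, $e^{-\cW(\sigma)/\kappa}\mathbf f$ is a power series in $\kappa$. By Proposition \ref{prop:limit} and the claim, so is $e^{-\cW/\kappa}e_l$, and its coefficients are holomorphic for $|u_k|<2\eta$ and regular $\sigma\in\sS$.

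Fix $j\in J$. Let $\mathcal R_j$ be the ring of power series whose exponents have $k(\beta)$ bounded above. Group the columns in pairs $\{w,s_jw\}$, and let $\mathsf B$ be the block diagonal matrix with blocks
\[
\begin{pmatrix}u_j^{-\nu/2}b_\nu&u_j^{\nu/2}b_{-\nu}\\ u_j^{-\nu/2}\theta b_\nu&u_j^{\nu/2}\theta b_{-\nu}\end{pmatrix},
\qquad\nu=(\bar w\mu,\alpha_j^\vee).
\]
By Proposition \ref{prop:rankone}, $\mathbf f=\mathbf g\mathsf B$, where $\mathbf g$ has entries in $\mathcal R_j$.

Similarly, $\mathsf F=\mathsf G\mathsf B$, where $\mathsf G$ has entries in $\mathcal R_j$. To see this, set $u_k=0$ for $k\notin J$ in (\ref{eq:rankone}) and differentiate. The two columns of a pair acquire the same coefficients, because (\ref{eq:ode}) is even in $\nu$ and
\[
e^{(\bar w\mu,z)}u_j^{-\nu/2}=e^{(\bar s_j\bar w\mu,z)}u_j^{\nu/2}.
\]
Now $\det\mathsf G=\det\mathsf F/\det\mathsf B$ is a non-zero constant. Hence $(e_l)=\mathbf g\mathsf G^{-1}$ has entries in $\mathcal R_j$, which is (\ref{eq:support}).

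Let $x=x'+\sum_{j\in J}t_j\alpha_j^\vee$, where $t_j\ge0$ and all $u_k<\eta$ at $x'$. For $\beta$ as in (\ref{eq:support}), the value of $u^\beta$ at $x$ is at most
\[
\eta^{\hgt\beta}\exp\Bigl(C\sum_{j\in J}t_j\Bigr).
\]
The point $x'$ lies in a bounded set and the $\alpha_j^\vee$ ($j\in J$) are linearly independent, so $\sum t_j=O(1+|x|)$. This proves convergence and moderate growth on $\Omega_J$.

Finally, write an arbitrary $x\in V$ as $\sum_{j\in I}t_j\alpha_j$. By adding a multiple of the relation $\bar\delta=0$, we can make all $t_j\ge0$ with one of them zero. Thus the $\Omega_J$ cover $V$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We first normalize $f$ by a regularized product of gamma functions over $R_+$.

\begin{proposition}\label{prop:gamma}
There is a formal Laurent series $\cG(\sigma)$ in $\kappa$, with coefficients holomorphic on $\sS$, such that
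\begin{gather}
\cG(\sigma)=\kappa^{-1}\bigl(\cY-\tau\sigma^2/2-\cW\bigr)+G+O(\kappa),\label{eq:G1}\\
\cG(s_j\cdot\sigma)-\cG(\sigma)=\varphi_{a_j}\bigl((\sigma,\alpha_j^\vee)+2\kappa/\alpha_j^2\bigr)\qquad(j\in I).\label{eq:G2}
\end{gather}
In particular, $\cY$ is $W$-invariant.
\end{proposition}

\begin{proof}
For $a\in R$, put
\[
\nu_a(\sigma)=(\sigma,\bar a^\vee)+\frac{2\kappa\hgt a}{\bar a^2},\qquad\epsilon_a=\frac{2\kappa p_a}{\bar a^2}.
\]
Then $\nu_a(s_j\cdot\sigma)=\nu_{s_ja}(\sigma)$ and $\nu_{a-p_a}=\nu_a+\epsilon_a$. Let $B_m$ be the Bernoulli numbers, with $B_1=-1/2$, and let $\varphi_a^{(-1)}(\nu)=\int_0^\nu\varphi_a$. The Euler--Maclaurin series
\[
S_a(\nu)=\sum_{m\ge0}\frac{B_m}{m!}\,\epsilon_a^{m-1}\varphi_a^{(m-1)}(\nu)
\]
depends only on the $\widehat W$-orbit of $a$, and satisfies $S_a(\nu+\epsilon_a)-S_a(\nu)=\varphi_a(\nu)$. Define $\cG=\frac12\sum_{a\in\Sigma}S_a(\nu_a)$. Expanding in $\kappa$ gives (\ref{eq:G1}).

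The set $\Sigma$ consists of the positive roots $a$ such that $a+p_a$ is negative, and $s_j$ changes the sign of no root other than $\pm a_j$. With $p=p_{a_j}$, it follows that $s_j\Sigma$ is obtained from $\Sigma$ by replacing $a_j$ with $a_j-p$, and $-a_j-p$ with $-a_j$. So the left side of (\ref{eq:G2}) is $\frac12\varphi_{a_j}(\nu_{a_j})-\frac12\varphi_{a_j}(-\nu_{a_j})=\varphi_{a_j}(\nu_{a_j})$. The coefficient of $\kappa^{-1}$ in (\ref{eq:G2}), together with Proposition \ref{prop:rankone}, gives the invariance of $\cY$.
\end{proof}

\begin{proposition}\label{prop:bethe}
There is $\tau_0>0$, with $e^{-\tau_0}<\eta$, such that $Y''$ is positive definite and $\nabla Y$ is a diffeomorphism of $V$ for all $\tau>\tau_0$. The solutions $\lambda_n$ are regular and real analytic in $\tau$. For fixed $n$ and $\tau\to\infty$,
\begin{equation}\label{eq:limits}
\tau^2E_n\to(2\pi n)^2,\qquad \tau^{-r}\det Y''(\lambda_n)\to1,\qquad\Psi_n(\tau y)\to\chi_n(y),
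\end{equation}
the last limit being locally uniform in $y\in\sA$.
\end{proposition}

\begin{proof}
The function $Y$ is real, since $\cW$ is even and has real coefficients. The derivative $\varphi_a'(\ii t)$ is real and bounded below for $t\in\R$. By Proposition \ref{prop:limit} and Cauchy's inequality, the derivatives of $\cW(\ii\lambda)$ are $O(\Lambda)$, uniformly in $\lambda\in V$. Hence $Y''\ge\tau-C$ on all of $V$, which proves the first assertion.

The bijection $\nabla Y$ is $W$-equivariant, so $\lambda_n$ is regular and $\nabla Y(0)=0$. It follows that $|\lambda_n|\le2\pi|n|/(\tau-C)$. Near the origin $Y''=\tau+O(1)$, so $\tau\lambda_n\to2\pi n$. Now (\ref{eq:limits}) follows from $E_n=\lambda_n^2+O(\Lambda)$, from $G(0)=0$, and from $u_j=e^{\tau a_j(y)}\to0$ at $x=\tau y$.
\end{proof}

From now on $\tau>\tau_0$, unless stated otherwise. In case (C), put
\[
\vartheta=\prod_{a\in R_+}\Bigl(\frac{1-u^a}{1+u^a}\Bigr)^{g_a}.
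\]
We call an analytic function of $x\in X$ and $\tau$ \emph{admissible} if it satisfies the following condition.
\begin{itemize}
\item[(T)] It has moderate growth in $x$, locally uniformly in $\tau$.
\item[(C)] Its quotient by $\vartheta$ extends analytically to a neighborhood of $\{(x,\tau)\mid x\in\tau\overline{\sA}\}$.
\end{itemize}

\begin{proposition}\label{prop:transport}
Fix $n\in P^{++}$, and put $\Xi_0=(\det Y''(\lambda_n))^{-1/2}\Psi_n$. Then $\Xi_0$ is admissible, and there is an admissible function $\Xi_1$ such that
\begin{equation}\label{eq:transport}
(H-E_n)\Xi_0=0,\qquad (H-E_n)\Xi_1=-2\,\partial_\tau\Xi_0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: stationary phase.} Define
\[
\Phi(\sigma)=\exp\Bigl((\sigma,x)+\frac{\tau\sigma^2}{2\kappa}+\cG(\sigma)\Bigr)f(u|\sigma,\kappa)
=e^{\cY/\kappa}\bigl(e^{(\sigma,x)+G}\fst+O(\kappa)\bigr).
\]
It satisfies $(H+2\kappa\partial_\tau)\Phi=0$.

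Let $\phi=\sum_{m\ge0}\kappa^m\phi_m(\sigma)$ be a formal series whose coefficients are holomorphic near the points $\ii w\lambda_n$. Put $\sigma=\ii\lambda$ and $\kappa=\ii t$, and let $\rho$ be a smooth cutoff supported near $W\lambda_n$ and equal to $1$ in a smaller neighborhood. We denote by $\langle e^{\cY/\kappa}\phi\rangle$ the asymptotic expansion as $t\to+0$, taken term by term in $m$, of
\[
(2\pi\ii t)^{-r/2}\int_V\chi_n(-\lambda/t)\,e^{\ii Y(\lambda)/t}\,\phi(\ii\lambda)\,\rho(\lambda)\,d\lambda .
\]
The $w$-th term of $\chi_n$ gives the phase $Y(\lambda)-2\pi(wn,\lambda)$. Its only critical point is $w\lambda_n$, and the Hessian there is positive definite. The critical value $S=Y(\lambda_n)-2\pi(n,\lambda_n)$ is independent of $w$, and $dS/d\tau=E_n/2$.

By the method of stationary phase, $\langle e^{\cY/\kappa}\phi\rangle$ is $e^{-S/\kappa}$ times a power series in $\kappa$. Each coefficient is a finite linear combination of derivatives of the $\phi_m$ at the regular points $\ii w\lambda_n$, with weights that are analytic in $\tau$. In particular,
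\[
\langle\Phi\rangle=e^{-S/\kappa}(\Xi_0+\kappa\,\Xi_1+\cdots),
\]
where $\Xi_0$ is as in the statement. Such expansions can be differentiated in parameters. So $(H+2\kappa\partial_\tau)\langle\Phi\rangle=0$, and its first two coefficients are (\ref{eq:transport}).

Let $w\in\widehat W$. Since $\cY$ is $W$-invariant, Taylor expansion shows that $\Phi(w\cdot\sigma)$ is again of the form $e^{\cY(\sigma)/\kappa}\phi$. The substitution $\lambda\mapsto-t\,w(-\lambda/t)$ preserves $d\lambda$ and multiplies $\chi_n(-\lambda/t)$ by $\det\bar w$. For small $t$, it changes $\rho$ only away from the critical points. Hence $\langle\Phi(w\cdot\sigma)\rangle=\det(\bar w)\langle\Phi\rangle$. For every proper subset $J$, we conclude that
\begin{equation}\label{eq:antisym}
\langle\Phi\rangle=|W_J|^{-1}\langle\Phi^J\rangle,\qquad
\Phi^J(\sigma)=\sum_{w\in\widehat W_J}\det(\bar w)\,\Phi(w\cdot\sigma).
\end{equation}

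\emph{Step 2: admissibility in case {\rm(T)}.} For $j\in J$ and $\nu=(\mu,\alpha_j^\vee)$, we have
\[
-e^{\varphi_{a_j}(\nu)}=\frac{\Gamma(\nu)}{\Gamma(-\nu)}=\frac{c_J(\bar s_j\mu)}{c_J(\mu)}.
\]
By (\ref{eq:G2}), the quantity $e^{\cG(\sigma)}/c_J(\mu)$ is therefore anti-invariant under $\widehat W_J$. Also
\[
(\sigma,x)+\frac{\tau\sigma^2}{2\kappa}=(\mu,z)+\frac{\tau\mu^2}{2\kappa}-\kappa(y_J,x)+\frac{\kappa\tau y_J^2}{2},
\]
and the last three terms are invariant. So Theorem \ref{thm:branching} gives
\[
\Phi^J=\frac{1}{c_J(\mu)}\exp\Bigl(\cG(\sigma)+\frac{\tau\mu^2}{2\kappa}-\kappa(y_J,x)+\frac{\kappa\tau y_J^2}{2}\Bigr)
\sum_{l=1}^Ne_l\cdot P_l(\partial)K^J_\mu(z).
\]
Divide by $e^{\cY/\kappa}$ and expand in $\kappa$. The resulting identities hold near $x=0$, and hence on $\Omega_J$ by analytic continuation. By Theorem \ref{thm:branching} and Fact \ref{fact:open}(2), each coefficient has moderate growth on $\Omega_J$, locally uniformly in $\tau$ and in regular $\sigma\in\sS$. The same is then true of its derivatives in $\sigma$. By (\ref{eq:antisym}), each $\Xi_m$ has moderate growth on every $\Omega_J$, and these sets cover $V$.

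\emph{Step 3: admissibility in case {\rm(C)}.} Take $J=\{j\}$, and use the notation of Proposition \ref{prop:rankone}. By (\ref{eq:rankone}) and (\ref{eq:G2}),
\[
\Phi^{\{j\}}=e^{\tau\sigma^2/2\kappa+\cG(\sigma)}\cdot e^{(\sigma,x)}u_j^{-\nu/2}\cdot(A\,b+B\,\theta b),
\qquad b=b_\nu-e^{\varphi_{a_j}(\nu)}b_{-\nu}.
\]
Here $b_\nu=u_j^{\nu/2}(1-u_j)^g\,{}_2F_1(g,g+\nu;1+\nu;u_j)$. By Gauss's connection formula, $b$ is a multiple of
\[
u_j^{\nu/2}(1-u_j)^g\,{}_2F_1(g,g+\nu;2g;1-u_j).
\]
Below, even and odd refer to the reflection of $x$ in the wall $u_j=1$. Let $X_j$ be the union of $X$, its mirror image in this wall, and their common open face. We work on $X_j+\ii D$, where $D\subset V$ is a small ball about $0$.

Equation (\ref{eq:ode}) is invariant under $u_j\mapsto1/u_j$, and $b$ is its solution with exponent $g$ at $u_j=1$. The product of the factors of $\vartheta$ with $a\ne a_j$ is even and has no zeros. Hence $b/\vartheta$ extends to an even holomorphic function. Likewise $\theta b/\vartheta$ extends to an odd function with at most a simple pole on the wall.

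Solving (\ref{eq:rankone}) for $A$ and $B$, and using Proposition \ref{prop:limit}, we see that $e^{-\cW/\kappa}A$ and $e^{-\cW/\kappa}B$ are power series in $\kappa$. For regular $\sigma\in\sS$, their coefficients are Laurent series that converge on $X+\ii V$. They are even and odd, respectively. So they also converge over the mirror image of $X$, and over the convex hull of the two alcoves.

Finally, $e^{\kappa x^2/2\tau}e^{(\sigma,x)}u_j^{-\nu/2}$ is even, because the derivative of its logarithm along $\alpha_j^\vee$ is $2\kappa\log u_j/(\tau\alpha_j^2)$. By (\ref{eq:antisym}), the two functions
\[
\Xi_0/\vartheta,\qquad \bigl(\Xi_1+x^2\,\Xi_0/2\tau\bigr)/\vartheta
\]
extend to even holomorphic functions on $X_j+\ii D$, for every $j$.

The affine Weyl group acts simply transitively on alcoves. Repeated reflection therefore extends both functions to $(V\setminus Z)+\ii D$, where $Z$ is the union of the faces of codimension at least two. Near a smooth point, the missing set is $\{\re z_1=\re z_2=0\}$ in suitable coordinates. The small discs $z_2=t-z_1^2$ avoid it for $t>0$, and for $t=0$ they meet it only at the center. Hartogs' continuity principle removes the singularity. The strata of higher codimension are then removed in the same way. The extensions are given by Cauchy integrals, so they remain analytic in $\tau$.
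\end{proof}

The last ingredient prevents eigenvalues from escaping as $\tau\to\infty$. For $\psi\in L^2(X)$, we write $\widetilde\psi(y)=\tau^{r/2}\psi(\tau y)$, extended by zero to $V$ in case (C).

\begin{proposition}\label{prop:branches}
{\rm(1)} In case {\rm(T)}, let $\psi$ solve $H\psi=E\psi$ with $E$ real. If $\psi$ has moderate growth or lies in $L^2(V)$, then $\psi$ and its derivatives decay faster than every exponential.

{\rm(2)} In both cases, the eigenvalues of $H$, with multiplicities, are the values of functions $\cE_1(\tau),\cE_2(\tau),\dots$ that are real analytic on the whole range of $\tau$ in Definition \ref{def:H}. For each $k$, the function $\tau^2\cE_k(\tau)$ is bounded as $\tau\to\infty$.

{\rm(3)} Let $\psi_\tau$ be eigenfunctions of bounded norm, with eigenvalues $O(\tau^{-2})$, along a sequence $\tau\to\infty$. Then a subsequence of $\widetilde\psi_\tau$ converges in $L^2(V)$ to a function vanishing outside $\sA$.
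\end{proposition}

\begin{proof}
(1) An $L^2$ solution is bounded, because $\Delta|\psi|\ge-E|\psi|$. So in either case $\psi=O(e^{C|x|})$, and we may take $\psi$ real. Let $\omega_\pm=\exp(\pm C'\sqrt{1+x^2})$ with any $C'>C$. Outside a large ball, $U>E$ and $(H-E)\omega_\pm\ge0$. The maximum principle gives $|\psi|\le C''\omega_-+\epsilon\,\omega_+$ for every $\epsilon>0$, with $C''$ independent of $\epsilon$. Let $\epsilon\to0$. The derivatives are handled by interior elliptic estimates.

(2) In case (T), the operators $H$ form a self-adjoint holomorphic family of type (B) with compact resolvent. In case (C), the same holds for $\tau^2H$ written in the variable $y=x/\tau$, with fixed form domain $H_0^1(\sA)$. The existence of analytic eigenvalues $\cE_k$, with analytic orthonormal eigenfunctions, is the theorem of Rellich and Kato \cite[VII, Theorem 3.9 and Remark 4.22]{Ka}.

In case (C), the potential of $\tau^2H$ is a combination of the functions $\tau^2/\sinh^2(\tau a(y)/2)$ with non-negative coefficients. These decrease with $\tau$, so $\tau^2\cE_k$ is non-increasing.

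In case (T), let $\psi$ be a real normalized eigenfunction for $\cE=\cE_k$, analytic in $\tau$. Then $\cE'=-\int U\psi^2<0$, so $\cE$ is bounded for $\tau\ge0$. Multiply the equation by $U\psi$ and integrate, using (1). Since $\Delta U\le CU$, we get
\[
\int U^2\psi^2\le\cE\int U\psi^2+\frac12\int(\Delta U)\psi^2\le C_1\int U\psi^2\qquad(\tau\ge0).
\]
The virial identity and the inequality $\log u\le u$ give
\[
2\int|\nabla\psi|^2=\int(x,\nabla U)\psi^2=\sum_j\alpha_j^2\int(\tau+\log u_j)u_j\psi^2\le(\tau+C_2)\int U\psi^2 .
\]
Thus $2\cE\le-(\tau+C_2+2)\cE'$. This says that $(\tau+C_2+2)^2\cE$ is non-increasing.

(3) The functions $\widetilde\psi_\tau$ are bounded in $H^1(V)$. In case (T), we have $U\ge\min_j\alpha_j^2$ outside $\tau\sA$, so their squared norms outside $\sA$ are $O(\tau^{-2})$. In case (C) they vanish there. The assertion follows from Rellich's compactness theorem.
\end{proof}

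\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is contained in Proposition \ref{prop:bethe}. Write $\Xi_0^n$ and $\Xi_1^n$ for the functions of Proposition \ref{prop:transport}.

In case (T), $\Xi_0^n$ and its derivatives in $x$ decay faster than every exponential by Proposition \ref{prop:branches}(1). The proof of that proposition shows that the decay is locally uniform in $\tau$. The functions $\Xi_1^n$ and $\partial_\tau\Xi_0^n$ have moderate growth, the latter by (\ref{eq:transport}). In case (C), the function $\vartheta$ vanishes on $\partial X$, and it is locally Lipschitz in $(x,\tau)$ because $g_a\ge1$. So $\Xi_0^n$ and $\Xi_1^n$ lie in $H_0^1(X)$, and $\partial_\tau\Xi_0^n$ is bounded.

In both cases, $\Xi_0^n$ therefore lies in the domain of $H$, and the differentiation and integration by parts below are justified. If $E_n$ and $E_{n'}$ coincide as functions of $\tau$, then (\ref{eq:transport}) gives
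\[
-2\frac{d}{d\tau}(\Xi_0^n,\Xi_0^{n'})_{L^2}
=\bigl((H-E_n)\Xi_1^n,\Xi_0^{n'}\bigr)_{L^2}+\bigl(\Xi_0^n,(H-E_n)\Xi_1^{n'}\bigr)_{L^2}=0 .
\]
Otherwise the inner product vanishes outside a discrete set of $\tau$, and hence identically. So it is always independent of $\tau$. By (\ref{eq:limits}) and Proposition \ref{prop:branches}(3), we have $\widetilde\Xi_0^n\to\chi_n1_{\sA}$ in $L^2(V)$ as $\tau\to\infty$. Therefore
\[
(\Xi_0^n,\Xi_0^{n'})_{L^2}=\delta_{n,n'}\,|W|\vol(\sA)\qquad(\tau>\tau_0).
\]
This proves the orthogonality and the norm formula.

It remains to prove completeness. At each $\tau>\tau_0$, the value $E_n(\tau)$ is one of the countably many numbers $\cE_k(\tau)$. By analyticity, $E_n$ coincides with some $\cE_k$ on $(\tau_0,\infty)$. For a function $\cE$ in the list $(\cE_k)$, let $m(\cE)$ be the number of $k$ with $\cE_k=\cE$, and let $m'(\cE)$ be the number of $n$ with $E_n=\cE$. For all but countably many $\tau$, distinct functions in the list take distinct values. At such $\tau$, the eigenspace of $\cE(\tau)$ has dimension $m(\cE)$, so $m'(\cE)\le m(\cE)$.

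Suppose that $m'(\cE)<m(\cE)$. Along a sequence of such $\tau$ tending to infinity, we can choose normalized eigenfunctions $\psi_\tau$ with eigenvalue $\cE(\tau)$ that are orthogonal to every $\Xi_0^n$. By Proposition \ref{prop:branches}(2) and (3), a subsequence of $\widetilde\psi_\tau$ converges to a unit vector of $L^2(\sA)$. This vector is orthogonal to every $\chi_n$, which is impossible.

Hence $m'(\cE)=m(\cE)$ for every $\cE$, and there is a bijection $n\mapsto k$ with $E_n=\cE_k$ on $(\tau_0,\infty)$. This proves (3). It also shows that, for every $\tau>\tau_0$, the number of $\Psi_n$ in each eigenspace of $H$ equals the dimension of that eigenspace. So the $\Psi_n$ form a basis, and (2) follows.
\end{proof}

\end{document}
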